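\documentclass[11pt,reqno]{amsart}

\usepackage{amssymb,amsmath,amsfonts,amsthm}
\usepackage{bm,cite}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\ii}{{\rm i}}
\newcommand{\DD}{\mathsf D}
\newcommand{\TT}{\mathbf T}
\newcommand{\tn}{\widetilde\nabla}

\allowdisplaybreaks[4]

\begin{document}

\title[Unique continuation in rough random media]{Unique continuation for acoustic and electromagnetic scattering in random media of arbitrary H\"older regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35B60, 35R60, 60H25, 35Q61}

\keywords{unique continuation, the Helmholtz equation, Maxwell's equations, random media, microlocally isotropic Gaussian random field, Carleman estimate}

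\begin{abstract}
We study time-harmonic acoustic and electromagnetic waves in media whose leading coefficients are exponentials of Gaussian random fields with Hurst index $H$. The strong unique continuation property is shown to hold almost surely for every $H>0$, whereas the best deterministic theorem in three dimensions requires the H\"older exponent $1/2$. As consequences, both scattering problems are almost surely well-posed at all wavenumbers, and strong unique continuation holds for the renormalized Helmholtz equation with a white noise medium in three dimensions.
\end{abstract}

\maketitle

\section{Introduction}

Waves in the turbulent atmosphere or in the earth's crust travel through media which fluctuate on all scales. The usual models are Gaussian random fields with a power law spectrum. Their roughness is measured by a Hurst index $H$: the realizations are H\"older continuous of every order below $H$, and no better. The Kolmogorov spectrum has $H=1/3$, and the spectra fitted to seismic data often have smaller indices \cite{I78,SFM12}. The theory of scattering by an inhomogeneous medium rests on the unique continuation principle, which gives uniqueness for the direct problem and underlies many results on inverse problems \cite{CK13}. In three dimensions, the known forms of this principle do not reach leading coefficients of such roughness. We prove it here, with probability one, for every $H>0$.

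In the acoustic problem, the pressure $u$ satisfies
\begin{align}\label{eq:A}
\nabla\cdot(\gamma\nabla u)+k^2(1+\rho)u=f\quad\text{in}~\R^d
\end{align}
together with the Sommerfeld radiation condition
\begin{align}\label{eq:RCA}
\lim_{|x|\to\infty}|x|^{\frac{d-1}2}\left(\partial_{|x|}u-\ii ku\right)=0.
\end{align}
Here $k>0$ is the wavenumber, $\gamma$ is the reciprocal of the mass density, and the contrast $\rho$ and the source $f$ may be distributions. In the electromagnetic problem, the fields $\bm E$ and $\bm H$ satisfy Maxwell's equations
\begin{align}\label{eq:M}
\nabla\times\bm E=\ii k\mu\bm H,\qquad\nabla\times\bm H=-\ii k\varepsilon\bm E+\bm J\quad\text{in}~\R^3
\end{align}
and the Silver--M\"uller radiation condition
\begin{align}\label{eq:RCM}
\lim_{|x|\to\infty}\left(\bm H\times x-|x|\bm E\right)=0.
\end{align}
Inside a bounded domain, $\log\gamma$, $\log\varepsilon$ and $\log\mu$ are Gaussian fields whose covariance operators have order $-m=-d-2H$ (cf. Assumption \ref{as:X}). The main examples are the microlocally isotropic fields of \cite{LPS08,CHL19}.

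For $\gamma=1$ and a microlocally isotropic $\rho$ of order $-m_\rho$ with $m_\rho\in(d-1,d]$, Li and Wang \cite{LW21} proved the well-posedness of \eqref{eq:A}--\eqref{eq:RCA}. Their key step is a unique continuation theorem for compactly supported solutions. Li and Zhu \cite{LZ26} extended the well-posedness to all $\rho$ of H\"older regularity greater than $-1$. These arguments use the medium only through the regularity of its realizations. For rough leading coefficients, the deterministic theory is as follows. Strong unique continuation holds for bounded coefficients in the plane \cite{A12} and for Lipschitz coefficients in all dimensions \cite{GL86}; see \cite{NW12,BCT12} for Maxwell's equations. For $d\ge3$ it fails for matrix coefficients in every H\"older class below Lipschitz \cite{P63,M74}, and there can even be compactly supported eigenfunctions \cite{F01}. For scalar coefficients, Liu \cite{L26} recently proved strong unique continuation for $\nabla\cdot(\gamma\nabla u)=0$ with $\gamma\in C^{1/2}$. This does not apply to Gaussian media with $H\le1/2$. The value $H=1/2$ also arises, after an exponential transform, from \eqref{eq:A} with $\gamma=1$ and a white noise $\rho$ in $\R^3$, that is, from the continuous Anderson Hamiltonian. Strong unique continuation for this operator was proved by Moench \cite{M25} in dimensions one and two.

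Our purpose is to show that random media have no such threshold. Away from the sources, both \eqref{eq:A} and \eqref{eq:M} reduce to an inequality
\begin{align}\label{eq:S}
\sum_{i=1}^l\big(|\nabla\wedge E_i|+|\nabla\cdot(\gamma_iE_i)|\big)\le C_0|E|
\end{align}
for a tuple $E=(E_1,\dots,E_l)$ of vector fields, where $\gamma_i=a_ie^{s_iX_i}$ and the $X_i$ are Gaussian. The main result is Theorem \ref{tm:main}. \emph{In every dimension and for every $H>0$, with probability one, all solutions of \eqref{eq:S} satisfy a three-ball inequality, and a solution which vanishes to infinite order at a point, or on a set of positive measure, vanishes identically.} A single event serves for all domains, all $C_0$, all real $s_i$, and all positive $a_i$ of H\"older exponent greater than $1/2$, so these data may depend on the realization. We deduce that both scattering problems are almost surely well-posed for all $k>0$ (Theorems \ref{tm:wellA} and \ref{tm:wellM}), and that the three-dimensional Anderson Hamiltonian has the strong unique continuation property (Theorem \ref{tm:white}). Matrix-valued coefficients and the elastic wave equation are not treated.

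The obstacle is the following. A Carleman estimate with large parameter $\tau$ absorbs oscillations of $\gamma$ at frequency $\tau$ if their size is at most about $\tau^{-1/2}$. Ours have size $\tau^{-H}$. They also displace the characteristic set of the conjugated operator, through a series with more and more relevant terms as $H\to0$. We never compute this displacement. Instead, we show that a regularized inverse of the conjugated operator is close to its expectation. A commutator identity then forces the displaced set to have codimension two, and this in turn gives the closeness on the next finer scale.

Several tools are borrowed. The regularization is the Hermitization used for non-Hermitian random matrices \cite{G85}, and the induction on the spectral scale is modeled on local laws \cite{ESY09}. Matrix concentration inequalities were applied to self-adjoint random Schr\"odinger operators by Black, Drogin and Hern\'andez \cite{BDH25,H25}. Passing from linear Carleman weights to local uniqueness by conformal maps and localization goes back to \cite{KRS87,W92}. Division by a coefficient mollified at the Carleman wavelength is used in \cite{L26}.

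Section 2 describes the random fields and recalls three Gaussian inequalities. Section 3 contains the Carleman estimate for stationary media, and Section 4 the unique continuation principle. The acoustic and electromagnetic problems are discussed in Sections 5 and 6.

\section{Preliminaries}

This section fixes the notation and collects the probabilistic facts needed later.

\subsection{Notation and Gaussian inequalities}

Let $d\ge2$. The symbol $\|\cdot\|$ stands for the $L^2$ norm or the corresponding operator norm. We write $B(x,r)$ for balls, $B_r=B(0,r)$, $\DD=-\ii\nabla$, $\langle\DD\rangle=(I-\Delta)^{1/2}$, and $\nabla\wedge F=(\partial_iF_j-\partial_jF_i)_{i<j}$ for a vector field $F$. With $\bm e_1$ the first coordinate vector, let
\[
\tn:=\nabla-\bm e_1=e^{x_1}\nabla e^{-x_1}.
\]
In any dimension, $\chi$ is a fixed smooth function with $1_{B_1}\le\chi\le1_{B_2}$. A solution of \eqref{eq:S} is a tuple $E\in L^2_{loc}$ for which the distributions on the left are functions and the inequality holds almost everywhere. The real white noise is denoted by $\dot W$, and $\E_q\xi:=(\E\xi^q)^{1/q}$ for a random variable $\xi\ge0$.

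\begin{lemma}\label{lm:gauss}
Let $q\ge2$ and $N\ge2$. The following hold with $C=C(q,d)$.
\begin{itemize}
\item[(i)] Let $F$ be a continuous centered Gaussian field on a ball or cube of diameter at most $N$. If $\E_2|F(x)|\le\theta$ and $\E_2|F(x)-F(y)|\le N\theta|x-y|$, then $\E_q\sup|F|\le C\theta\sqrt{\log N}$.
\item[(ii)] If $F$ is a deterministic square integrable function with values in the matrices with at most $N$ rows and columns, then
\[
\E_q\Big\|\int F\,dW\Big\|\le C\sqrt{\log N}\Big(\Big\|\int F^*F\,dy\Big\|+\Big\|\int FF^*dy\Big\|\Big)^{1/2}.
\]
\item[(iii)] Let $Z$ and $Z'$ be independent copies of a centered Gaussian vector in a separable Banach space. If $F$ is a Banach space valued $C^1$ map with bounded derivative, then
\[
\E_q\|F(Z)-\E F(Z)\|\le\frac\pi2\,\E_q\|F'(Z)[Z']\|.
\]
\end{itemize}
\end{lemma}

Part (i) is Dudley's bound \cite[Chapter 11]{LT91}. Part (ii) is the noncommutative Khintchine inequality, and follows from \cite[Theorem 1.5]{T12} by expanding $F$ in an orthonormal basis. Part (iii) is the Maurey--Pisier inequality \cite[Theorem 2.2]{P86}, which is obtained by differentiating $F(Z\sin t+Z'\cos t)$ in $t$.

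\subsection{Gaussian random media}

We consider the following class of fields.

\begin{assumption}\label{as:X}
Let $X=\sigma\mathcal A\dot W$, where $\sigma$ is a real bounded Lipschitz function and $\mathcal A$ is a real pseudo-differential operator with symbol in $S^{-m/2}_{1,0}(\R^d\times\R^d)$. The index $H:=(m-d)/2$ is positive.
\end{assumption}

The standard example is $\sqrt\phi\,(I-\Delta)^{-m/4}\dot W$, with $\phi\equiv1$ or with any strength $0\le\phi\in C_0^\infty(\R^d)$. From now on we fix $\nu$ with $0<\nu<\min\{H,1/2\}$. When several fields occur, the same $\nu$ is used for all of them.

\begin{definition}
A function $\gamma$ on an open set $D$ is called $X$-admissible if $\gamma=ae^{sX}$, where $s\in\R$ and $0<a\in C^\alpha_{loc}(D)$ for some $\alpha\in(1/2,1]$.
\end{definition}

\begin{lemma}\label{lm:dyadic}
Let $X$ satisfy Assumption \ref{as:X}. Then $X=X_*+\sum_tX_t$, where $t$ runs over $1,\frac12,\frac14,\dots$, the field $X_*$ is almost surely locally Lipschitz, and
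\[
X_t(x)=\int K_t(x,x-x')\,dW(x').
\]
The kernel $K_t(x,z)$ vanishes for $|z|\ge t$ and satisfies
\begin{align}\label{eq:Kt}
|\nabla_x^i\nabla_z^jK_t|\le C_jt^{\nu-d/2-j},\qquad i=0,1,\quad j\ge0.
\end{align}
Almost surely, on each bounded set, $|X_t|+t|\nabla X_t|\le Ct^\nu$ with a random constant independent of $t$. In particular, $X\in C^\nu_{loc}$.
\end{lemma}

\begin{proof}
Choose $\nu<\nu'<\min\{H,1/2\}$. The kernel $K(x,x-x')$ of $\mathcal A$ satisfies $|\nabla_x^i\nabla_z^jK(x,z)|\le C|z|^{\nu'-d/2-j}$, with rapid decay for large $z$ (cf. \cite[Chapter VI, \S4]{S93}). Let
\[
K_t(x,z)=\sigma(x)K(x,z)\big(\chi(2z/t)-\chi(4z/t)\big).
\]
The remaining part $X_*$ is $\sigma$ times a smooth field. The bound \eqref{eq:Kt} holds even with $\nu'$ in place of $\nu$. The pathwise bounds thus follow from the Borel--Cantelli lemma and Lemma \ref{lm:gauss}(i), applied before multiplication by $\sigma$.
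\end{proof}

\begin{remark}
Let $X$ be any centered microlocally isotropic Gaussian field of order $-m$ with $m>d$, i.e., its covariance $Q$ is a classical pseudo-differential operator with principal symbol $\phi(x)|\xi|^{-m}$. Then Theorem \ref{tm:main}(ii) also applies to $X$ in the set $\{\phi>0\}$. Indeed, if $\psi$ is a cutoff supported there, the symbolic calculus gives a real $\mathcal A$ such that $\psi(Q-\mathcal A\mathcal A^*)\psi$ has a smooth kernel. The positive and negative parts of this operator are the covariances of smooth Gaussian fields $Z_\pm$. With independent summands, $\psi X+Z_-$ and $\psi\mathcal A\dot W+Z_+$ have the same law, and adding a smooth function to $X$ does not change the admissible class.
\end{remark}

\section{The Carleman estimate for stationary media}

In this section the unit of length is the wavelength determined by the Carleman weight. In these units the medium is weak, but it has to be controlled over distances which are an arbitrary power of its inverse strength.

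\begin{assumption}\label{as:Y}
Let $A\ge1$ be fixed and let $\lambda>0$ be small. Let $Y=\sum_{R\in\mathcal R}k_R*\dot W$, where $\mathcal R\subset[\lambda^A,\lambda^{-A}]$ has at most $A|\log\lambda|$ elements. Each $k_R$ is real and smooth, vanishes outside $B_R$, and satisfies $|\nabla^jk_R|\le\lambda R^{-d/2-j}$ for $0\le j\le3$.
\end{assumption}

Constants in this section depend only on $d$, $A$ and the exponents which appear. For a random variable $\xi\ge0$ and a number $\theta$, we write $\xi\prec\theta$ if $\E_q\xi\le C_{q,\kappa}\lambda^{-\kappa}\theta$ for all $q<\infty$ and $\kappa>0$. This relation is preserved by products. It is also preserved by the maximum of $\lambda^{-C}$ variables which satisfy it uniformly. It implies that $\xi\le\lambda^{-\kappa}\theta$ \emph{with overwhelming probability}, that is, outside an event of probability $O(\lambda^N)$ for every $N$.

\subsection{The regularized resolvent}

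Put $\Lambda=\lambda^{-2A-1}$. We need $Y$ only in the ball of radius $2\lambda^{-A}$. There it does not change if $\dot W$ is restricted to $[-\Lambda/2,\Lambda/2]^d$ and extended periodically. Hence we work on the torus $\mathbb T=(\R/\Lambda\mathbb Z)^d$, with dual lattice $\Gamma=(2\pi/\Lambda)\mathbb Z^d$ and geodesic distance $|x-y|$.

Split $Y=Y^-+Y^+$ according to $R<1$ or $R\ge1$, and let $Z=(Y^-,\nabla Y^+)$. Then
\begin{align}\label{eq:Z}
Z=\sum_{R\in\mathcal R}\ell_R*\dot W,\qquad|\ell_R|\le\frac{\lambda R^{-d/2}}{\max\{R,1\}}1_{B_R},
\end{align}
and Lemma \ref{lm:gauss}(i) gives
\begin{align}\label{eq:sup}
\|Y^+\|_{L^\infty}+\|Z\|_{L^\infty}\prec\lambda,\qquad\|\nabla Z\|_{L^\infty}\prec\lambda^{1-A}.
\end{align}
The operator $P=-e^{-Y^+}\tn\cdot e^{2Y}\tn e^{-Y^+}$ has the sesquilinear form
\begin{align*}
\langle Pw,w'\rangle&=\int e^{2Y^-}\big(\nabla w-(\bm e_1+\nabla Y^+)w\big)\cdot\overline{\big(\nabla w'+(\bm e_1-\nabla Y^+)w'\big)}\,dx\\
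&=:\int\mathsf C(Z)(\nabla w,w)\cdot\overline{(\nabla w',w')}\,dx,
\end{align*}
where $\mathsf C$ is a fixed smooth matrix function on $\R^{1+d}$. Define
\[
V(z)=\chi(\lambda^{-1/2}z)\big(\mathsf C(z)-\mathsf C(0)\big),\qquad p(\xi)=\frac{|\xi|^2-1+2\ii\xi_1}{1+|\xi|^2},
\]
so that $|V|\le C\lambda^{1/2}$ and $|V'|\le C$. Let $J_0=(\nabla,1)\langle\DD\rangle^{-1}$, which is an isometry from $L^2(\mathbb T)$ into $L^2(\mathbb T)^{d+1}$. If $\|Z\|_{L^\infty}\le\lambda^{1/2}$, then
\begin{align}\label{eq:PT}
\langle\DD\rangle^{-1}P\langle\DD\rangle^{-1}=p(\DD)+J_0^*V(Z)J_0.
\end{align}
To obtain finite matrices we put $\Pi=\chi(\DD/\Lambda)$ and $J=J_0\Pi$, which has rank at most $C\Lambda^{2d}$. For every realization and every $\eta>0$, define
\[
T=p(\DD)+J^*V(Z)J,\qquad\TT=\begin{pmatrix}0&T\\T^*&0\end{pmatrix}=:\TT_0+J^*\mathbf V(Z)J,
\]
\[
G_\eta=(\TT-\ii\eta)^{-1},\qquad U_\eta=\eta G_\eta,\qquad M_\eta=\E U_\eta.
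\]
Here $\TT_0$ corresponds to $Z=0$, and $J$ acts on each of the two components. Since $\TT$ is self-adjoint, $\|U_\eta\|\le1$. The quantity to be estimated is
\[
\Theta(\eta)=1+\sup_{x\in\mathbb T,\,R\ge1}R^{-1}\|1_{B(x,R)}JG_\eta\|.
\]
We have $G_\eta G_\eta^*=G_\eta^*G_\eta=(\TT^2+\eta^2)^{-1}$. Thus $G_\eta$ may be replaced by $G_\eta^*$ in this definition, and
\begin{align}\label{eq:mono}
\Theta(\eta)\le1+\eta^{-1},\qquad\Theta(\eta')\le\Theta(\eta)\le\frac{\eta'}\eta\Theta(\eta')\quad\text{for}~\eta\le\eta'.
\end{align}

For $\theta\in\Gamma$ and an operator $S$, write $S^\theta=e^{-\ii\theta\cdot x}Se^{\ii\theta\cdot x}$. The symbols of $J$ and $\TT_0$ are bounded and Lipschitz, uniformly in $\lambda$. Therefore
\begin{align}\label{eq:mod}
\|J^\theta-J\|+\|\TT_0^\theta-\TT_0\|\le C|\theta|,\qquad\|(\TT^\theta-\TT)-(\TT_0^\theta-\TT_0)\|\le C\lambda^{1/2}|\theta|.
\end{align}

\begin{lemma}\label{lm:decay}
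Let $B=B(y,R)$ and $B_0=B(x_0,R_0)$ with $R,R_0\ge1$. Then, for every realization,
\[
\|1_BJG_\eta^*J^*1_{B_0}\|\le C\Theta(\eta)^2\frac{RR_0}{R+|y-x_0|}.
\]
\end{lemma}

\begin{proof}
The left side is at most $\Theta\min\{R,R_0\}$, which suffices if $|y-x_0|\le4d(R+R_0)$. Otherwise let $\ell=|y-x_0|/(4d)$ and $\psi=\chi((\cdot-x_0)/\ell)$. This function equals one on $B_0$ and zero on $B$, and its Fourier coefficients satisfy $\sum_\theta|\theta||\hat\psi_\theta|\le C/\ell$. By \eqref{eq:mod}, its commutators with $J$, $J^*$ and $\TT$ have norm at most $C/\ell$. The operator to be estimated equals
\[
1_B[JG_\eta^*J^*,\psi]1_{B_0}=1_B\big([J,\psi]G_\eta^*J^*+JG_\eta^*[\psi,\TT]G_\eta^*J^*+JG_\eta^*[J^*,\psi]\big)1_{B_0}.
\]
Its norm is at most $C\ell^{-1}(\Theta R_0+\Theta^2RR_0+\Theta R)$, which proves the lemma.
\end{proof}

Next we show that $\Theta$ controls the fluctuations of the resolvent.

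\begin{lemma}\label{lm:conc}
For $\eta>0$, $q\ge2$ and any ball $B_0=B(x_0,R_0)$ with $R_0\ge1$,
\begin{align*}
\E_q\|U_\eta-M_\eta\|&\le C\lambda(\log\Lambda)^3\,\E_q\Theta(\eta),\\
\E_q\|1_{B_0}J(U_\eta-M_\eta)\|&\le C\lambda(\log\Lambda)^3\,\eta R_0\,\E_q\big[\Theta(\eta)^3\big].
\end{align*}
\end{lemma}

\begin{proof}
As a function of $Z\in C(\mathbb T)^{1+d}$, the operator $U_\eta$ is $C^1$ with the bounded derivative
\[
Z'\mapsto-G_\eta J^*\mathbf V'(Z)[Z']JU_\eta.
\]
By Lemma \ref{lm:gauss}(iii), it suffices to estimate this expression, where $Z'$ is built from an independent noise $\dot W'$. We condition on $Z$.

Let $S_1,S_2$ be operators of rank at most $C\Lambda^{2d}$ and let $\omega_1,\omega_2$ be positive functions, all depending only on $Z$. Suppose that
\begin{align}\label{eq:omega}
\|1_BS_i\|\le R\inf_B\omega_i\quad\text{for every ball $B$ of radius $R\ge1$},\quad i=1,2.
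\end{align}
We claim that the conditional moments satisfy
\begin{align}\label{eq:NCK}
\E_q'\big\|S_1^*\mathbf V'(Z)[Z']S_2\big\|\le C\lambda(\log\Lambda)^{3/2}\big(\|\omega_1S_2\|+\|\omega_2S_1\|\big).
\end{align}
The contribution of one scale $R\in\mathcal R$ is $\int F\,dW'$, where $F(y)=S_1^*\mathbf V'(Z)[\ell_R(\cdot-y)]S_2$. Using \eqref{eq:Z}, and \eqref{eq:omega} for the ball $B(y,\max\{R,1\})$, we get
\[
\|F(y)v\|\le C\lambda R^{-d/2}\|1_{B(y,R)}\omega_1S_2v\|.
\]
Squaring and integrating in $y$ gives $\|\int F^*F\,dy\|\le C\lambda^2\|\omega_1S_2\|^2$. In the same way, $\|\int FF^*dy\|\le C\lambda^2\|\omega_2S_1\|^2$. Lemma \ref{lm:gauss}(ii) and summation over $\mathcal R$ prove \eqref{eq:NCK}.

For both assertions we take $S_2=JU_\eta$ and $\omega_2=\eta\Theta$. For the first one, take $S_1=JG_\eta^*$ and $\omega_1=\Theta$. Both norms on the right of \eqref{eq:NCK} are then at most $\Theta$. For the second one, take
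\[
S_1=JG_\eta^*J^*1_{B_0},\qquad\omega_1(x)=\frac{C\Theta^2R_0}{1+|x-x_0|},
\]
which satisfy \eqref{eq:omega} by Lemma \ref{lm:decay}. Then $\|\omega_2S_1\|\le\eta\Theta^2R_0$. A decomposition into dyadic annuli about $x_0$ gives
\[
\|\omega_1S_2\|\le C\Theta^2R_0\sum_{1\le2^j\le d\Lambda}2^{-j}\|1_{B(x_0,2^j)}JU_\eta\|\le C\Theta^3\eta R_0\log\Lambda.
\]
Taking moments in $Z$ completes the proof.
\end{proof}

\subsection{The averaged resolvent}

Since $Z$ is stationary, $M_\eta$ commutes with translations. Thus it is a Fourier multiplier with a $2\times2$ matrix symbol $M_\eta(\xi)$. Let
\[
\epsilon=\frac1{\log\Lambda},\qquad\Xi_\eta=\{\xi\in\Gamma:\|M_\eta(\xi)\|>\epsilon\}.
\]
The set $\Xi_\eta$ plays the role of the $\eta$-neighborhood of the characteristic set. We do not know its position to precision $\eta$, but the next lemma shows that it is thin in two directions.

\begin{lemma}\label{lm:thin}
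Let $\eta_0\ge1/\Lambda$, and assume that $\E\|U_\eta-M_\eta\|\le\lambda^{1/2}$ for all $\eta\ge\eta_0$. Then, for $\eta\ge\eta_0$ and every ball $B$ of radius $R\ge1$,
\[
\|1_B1_{\Xi_\eta}(\DD)\|\le C\epsilon^{-2}\eta R.
\]
\end{lemma}

\begin{proof}
We first show that $M_\eta(\xi)$ is invertible on $\Xi_\eta$. The formula $U_\eta=\eta(\TT+\ii\eta)(\TT^2+\eta^2)^{-1}$ shows that
\[
M_\eta(\xi)=\begin{pmatrix}\ii a_1&a_0\\\overline{a_0}&\ii a_2\end{pmatrix},\qquad a_1,a_2\in[0,1].
\]
The operator $I+2\ii U_\eta=(\TT+\ii\eta)(\TT-\ii\eta)^{-1}$ is unitary. By the hypothesis, the singular values of $I+2\ii M_\eta(\xi)$ are therefore within $2\lambda^{1/2}$ of $1$. The matrix ${\rm diag}(1,-1)(I+2\ii M_\eta(\xi))$ is Hermitian and has trace $2(a_2-a_1)$. Hence $a_2-a_1$ is within $2\lambda^{1/2}$ of $\{-1,0,1\}$. For fixed $\xi$, this difference is continuous in $\eta\in[\eta_0,\infty)$ and tends to zero as $\eta\to\infty$. It follows that $|a_2-a_1|\le2\lambda^{1/2}$. A matrix of the above form with $a_1=a_2$ is a multiple of a unitary matrix. So the singular values of $M_\eta(\xi)$ differ by at most $2\lambda^{1/2}$, and
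\begin{align}\label{eq:Minv}
\|M_\eta(\xi)^{-1}\|\le2/\epsilon\quad\text{for}~\xi\in\Xi_\eta.
\end{align}

We may assume that $\eta\le\epsilon^2$, since the lemma is trivial otherwise. From $\|\TT U_\eta\|\le\eta$ we get $\|\TT_0M_\eta\|\le\eta+C\lambda^{1/2}$, and therefore
\begin{align}\label{eq:near}
|p(\xi)|\le C\epsilon\quad\text{for}~\xi\in\Xi_\eta.
\end{align}
For $\theta\in\Gamma$, the resolvent identity reads
\[
U_\eta^\theta(\TT^\theta-\TT)U_\eta=\eta(U_\eta-U_\eta^\theta).
\]
We replace $\TT$ by $\TT_0$ using \eqref{eq:mod}, replace $U_\eta$ by $M_\eta$, and take the expectation of the errors. This gives
\[
\|M_\eta^\theta(\TT_0^\theta-\TT_0)M_\eta\|\le2\eta+C\lambda^{1/2}|\theta|.
\]
The operator on the left has the symbol $M_\eta(\xi+\theta)(\TT_0(\xi+\theta)-\TT_0(\xi))M_\eta(\xi)$. By \eqref{eq:Minv},
\begin{align}\label{eq:ward}
|p(\xi')-p(\xi)|\le C\epsilon^{-2}\big(\eta+\lambda^{1/2}|\xi'-\xi|\big)\quad\text{for}~\xi,\xi'\in\Xi_\eta.
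\end{align}

The zero set of $p$ is $\Sigma=\{\xi_1=0,\ |\xi|=1\}$, and $dp=\xi\cdot d\xi+\ii\,d\xi_1$ on $\Sigma$. Hence $\Sigma$ is covered by finitely many fixed open balls $\mathcal O$, each with an index $j\ge2$, such that
\[
|p(\xi')-p(\xi)|\ge c|\xi'-\xi|\quad\text{if}~\xi,\xi'\in\mathcal O~\text{and}~\xi'-\xi\in{\rm span}(\bm e_1,\bm e_j).
\]
Since $p\to1$ at infinity, \eqref{eq:near} shows that these balls cover $\Xi_\eta$ for small $\lambda$. By \eqref{eq:ward}, every plane parallel to ${\rm span}(\bm e_1,\bm e_j)$ meets $\Xi_\eta\cap\mathcal O$ in a set of diameter at most $C\epsilon^{-2}\eta$. As $\Lambda\eta\ge1$, this set has at most $C(\Lambda\epsilon^{-2}\eta)^2$ points.

Let $v$ have its spectrum in $\Xi_\eta\cap\mathcal O$, and let $x''$ denote the variables other than $x_1,x_j$. Parseval's identity in $x''$ and the Cauchy--Schwarz inequality yield
\[
\sup_{x_1,x_j}\int|v|^2dx''\le C(\epsilon^{-2}\eta)^2\|v\|^2.
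\]
It remains to integrate over a disk of radius $R$ and to sum over the balls $\mathcal O$.
\end{proof}

\begin{theorem}\label{tm:res}
Let $Y$ satisfy Assumption \ref{as:Y}. Then $\Theta(1/\Lambda)\prec1$.
\end{theorem}

\begin{proof}
We prove, for $\eta_0\in[1/\Lambda,1]$, that
\begin{align}\label{eq:boot}
\Theta(\eta_0)\prec\lambda^{-1/8}\quad\Longrightarrow\quad\Theta(\eta_0)\prec1.
\end{align}
By \eqref{eq:mono}, we can then start from $\eta_0=1$ and decrease $\eta_0$ by factors of at most $\lambda^{-1/8}$. The value $1/\Lambda$ is reached after a number of steps which depends only on $A$.

Assume the left side of \eqref{eq:boot}, and let $B$ be a ball of radius $R\ge1$. By \eqref{eq:mono} and Lemma \ref{lm:conc}, uniformly in $B$ and $\eta\ge\eta_0$,
\begin{align}\label{eq:small}
\|U_\eta-M_\eta\|\prec\lambda^{7/8},\qquad\|1_BJ(U_\eta-M_\eta)\|\prec\lambda^{5/8}\eta R.
\end{align}
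In particular, Lemma \ref{lm:thin} applies. Put $\bar\Theta=\E\Theta(\eta_0)$, so that $\|1_BJM_\eta\|\le\bar\Theta\eta R$. Dropping the index $\eta$, we write
\[
U^2=1_\Xi(\DD)M^2+M\cdot M1_{\Gamma\setminus\Xi}(\DD)+(U-M)U+M(U-M).
\]
Since $J$ commutes with $1_\Xi(\DD)$, Lemma \ref{lm:thin} and \eqref{eq:small} give
\begin{align}\label{eq:U2}
(\eta R)^{-1}\|1_BJU_\eta^2\|\le C\epsilon^{-2}+\epsilon\bar\Theta+\zeta_{B,\eta},\qquad\zeta_{B,\eta}\prec\lambda^{5/8}.
\end{align}
For real $t$ we have
\[
\frac1{t^2+\eta_0^2}\le C+C\sum_\eta\frac{\eta^2}{(t^2+\eta^2)^2},
\]
where $\eta$ runs over the numbers $2^j\eta_0\le1$ with $j\ge0$. By the spectral theorem,
\[
\|1_BJG_{\eta_0}\|^2\le C+C\sum_\eta\eta^{-2}\|1_BJU_\eta^2\|^2.
\]
Up to a constant factor, the supremum defining $\Theta$ may be taken over a fixed family of at most $C\Lambda^{d+1}$ balls. Thus \eqref{eq:U2} implies
\[
\Theta(\eta_0)\le C\sqrt{\log\Lambda}\,\big(\epsilon^{-2}+\epsilon\bar\Theta+\zeta\big),\qquad\zeta\prec\lambda^{5/8}.
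\]
We take expectations and absorb the term containing $\bar\Theta$, which is possible because $\epsilon\sqrt{\log\Lambda}\to0$. This gives $\bar\Theta\le C(\log\Lambda)^{5/2}$. Inserting this bound in the last display proves \eqref{eq:boot}.
\end{proof}

\subsection{The Carleman estimate}

For a function $g$ on $B_{2L}$, denote its oscillation on the unit scale by
\[
[g]_L=\sup\{|g(x)-g(y)|:x,y\in B_{2L},\ |x-y|\le1\}.
\]

\begin{theorem}\label{tm:carleman}
Let $Y$ satisfy Assumption \ref{as:Y}, and let $0<\kappa\le1$ and $1\le L\le\lambda^{-A}$. With overwhelming probability, uniformly in $Y$ and $L$,
\begin{align}\label{eq:carleman}
\|E\|\le\lambda^{-\kappa}L\Big(\|\tn\wedge E\|+\|\gamma^{-1}\tn\cdot(\gamma E)\|+[\log\gamma-2Y]_L\|E\|\Big)
\end{align}
for all positive continuous functions $\gamma$ on $B_{2L}$ and all vector fields $E\in L^2$ supported in $\overline{B_L}$.
\end{theorem}

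\begin{proof}
By \eqref{eq:sup} and Theorem \ref{tm:res}, we may assume that
\[
\Theta:=\Theta(1/\Lambda)\le\lambda^{-\kappa/2},\qquad\|Y^+\|_{L^\infty}+\|Z\|_{L^\infty}\le\lambda^{1/2},\qquad\|\nabla Z\|_{L^\infty}\le\lambda^{-A}.
\]
Let $\mathcal E$ be the expression in parentheses in \eqref{eq:carleman}, and let $g=\log\gamma-2Y$. There is nothing to prove unless $[g]_L\le1$ and $\mathcal E<\infty$. A mollification $g_1$ of $g$ at scale $1/2$ satisfies $|g-g_1|+|\nabla g_1|\le C[g]_L$ near $\overline{B_L}$. Expanding $\tn\cdot(e^{-g_1}\gamma E)$, we find
\[
\tn\cdot(e^{2Y}E+F)=f,\qquad F=e^{2Y}(e^{g-g_1}-1)E,\qquad\|F\|+\|f\|\le C\mathcal E.
\]

The symbol $\ii\xi-\bm e_1$ of $\tn$ has Hermitian length $(1+|\xi|^2)^{1/2}$. Projecting each Fourier coefficient of $E$ orthogonally onto this vector, we obtain on $\mathbb T$
\[
E=\tn u+E',\qquad\|u\|_{H^1}\le\|E\|,\qquad\|E'\|\le\|\tn\wedge E\|.
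\]
Let $w=e^{Y^+}u$ and $v=\langle\DD\rangle w$. Then $\|v\|\le C\|E\|$ and $\|Pw\|_{H^{-1}}\le C\mathcal E$. By \eqref{eq:PT}, this means that $\|(p(\DD)+S)v\|\le C\mathcal E$ with $S=J_0^*V(Z)J_0$.

We now insert the frequency cutoff. We have $\|S\|\le C\lambda^{1/2}$ and
\[
\|[\Pi,S]\|\le C\Lambda^{-1}\|\nabla Z\|_{L^\infty}\le C\lambda^{A+1}.
\]
Since $|p|\ge1/2$ on the spectrum of $(I-\Pi)v$,
\[
\|(I-\Pi)v\|\le C\|(p(\DD)+S)(I-\Pi)v\|\le C\big(\mathcal E+\lambda^{A+1}\|E\|\big).
\]
The same bound holds for $\|Tv\|$, because $p(\DD)+S-T=S(I-\Pi^2)-[\Pi,S]\Pi$. Applying $I=G_\eta(\TT-\ii\eta)$ with $\eta=1/\Lambda$ to the pair $(0,v)$ gives
\[
\|1_{B_L}Jv\|\le\Theta L\big(\|Tv\|+\Lambda^{-1}\|v\|\big).
\]
As $E$ is supported in $\overline{B_L}$ and $\|w\|_{H^1(B_L)}=\|1_{B_L}J_0v\|$, we conclude that
\[
\|E\|\le C\|w\|_{H^1(B_L)}+\|E'\|\le C\Theta L\big(\mathcal E+\lambda^{A+1}\|E\|\big).
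\]
The last term can be absorbed, since $\Theta L\lambda^{A+1}\le\lambda^{1/2}$. This proves \eqref{eq:carleman} for small $\lambda$.
\end{proof}

\section{The unique continuation principle}

We return to the fields of Assumption \ref{as:X}. The weight will be $\tau|x-x_*|^{-\beta}$ with $\beta=\nu/4$.

\subsection{Conformal charts}

Let $\bm v=(\frac12+\frac\beta4)\bm e_1$, and consider the M\"obius map
\[
\Psi(y)=\bm e_1-\frac{y+|y|^2\bm v}{1+2\bm v\cdot y+|\bm v|^2|y|^2}.
\]
It is conformal near the origin, with $\Psi(0)=\bm e_1$ and $\Psi'(0)=-I$. From $|\Psi(y)|^2=1-2y_1-\frac\beta2|y|^2+(2+\beta)y_1^2+O(|y|^3)$ we get
\begin{align}\label{eq:convex}
|\Psi(y)|^{-\beta}=1+\beta y_1+\frac{\beta^2}4|y|^2+O(|y|^3).
\end{align}
Thus the weight is strictly convex in this chart. For $x_*\in\R^d$, $r\in(0,1]$, an orthogonal matrix $O$ and a large real number $n$, define
\[
\Phi(y)=x_*+rO\Psi(y/n),\qquad h=r/n.
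\]
Then $\Phi'(0)=-hO$, and $|\Phi''|\le Ch/n$ for $|y|\le cn$. The next lemma transfers Theorem \ref{tm:carleman} to all these charts at once.

\begin{lemma}\label{lm:chart}
Let $X$ satisfy Assumption \ref{as:X}. The following holds almost surely. Let $\gamma$ be $X$-admissible in $D$ and let $K\subset D$ be compact. For every sufficiently small rational $\kappa>0$, there is $n_0$ such that
\[
\|E\|\le n^{3/4}\big(\|\tn\wedge E\|+\|\tn\cdot((\gamma\circ\Phi)E)\|\big)
\]
for all charts with $n\ge n_0$ and $B(x_*,2r)\subset K$, and all vector fields $E\in L^2$ supported in $\overline{B_L}$, where $L=n^{1/2+\kappa}$.
\end{lemma}

\begin{proof}
Fix a rational $\kappa\in(0,\nu/20]$ and an integer $N_0$. It suffices to construct an event of probability one for the parameters $\varpi=(x_*,r,O,s,n)$ with $|x_*|,|s|\le N_0$.

We first fix $\varpi$ and approximate $sX\circ\Phi$ by a stationary field. Consider the dyadic numbers $t=hR$ with $n^{-1/\nu}\le R\le L$. There are $O(\log n)$ of them, and they satisfy $t\le hL\le L/n\le n^{-1/4}$. The formula
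\[
\int F(x')\,dW(x')=\int F(\Phi(y'))|\det\Phi'(y')|^{1/2}dW_\varpi(y'),
\]
for $F$ supported in $\Phi(B_{4L})$, defines a white noise $\dot W_\varpi$ on $B_{4L}$. Only its values there will matter. Let
\[
k_R(z)=h^{d/2}K_t(\Phi(0),\Phi'(0)z),\qquad Y_\varpi=\frac s2\sum_Rk_R*\dot W_\varpi.
\]
By \eqref{eq:Kt}, $|\nabla^jk_R|\le Cn^{-\nu/4}R^{-d/2-j}$. Hence, for large $n$, the field $Y_\varpi$ satisfies Assumption \ref{as:Y} with $\lambda=n^{-\nu/5}$ and $A=A(\nu)$.

On $B_{4L}$ we have $|\Phi-\Phi(0)|\le CL/n$ and $|\Phi'-\Phi'(0)|\le ChL/n$. Thus \eqref{eq:Kt} gives, for $y\in B_{2L}$,
\begin{multline*}
\Big|K_t\big(\Phi(y),\Phi(y)-\Phi(y')\big)|\det\Phi'(y')|^{1/2}-k_R(y-y')\Big|\\
\le C\frac Ln\,t^\nu R^{-d/2}1_{\{|y-y'|\le2R\}}.
\end{multline*}
Both kernels are Lipschitz in $y$ with constant $Ct^\nu R^{-d/2-1}$.  By Lemma \ref{lm:gauss}(i),
\[
\sup_{B_{2L}}\Big|s\sum_tX_t\circ\Phi-2Y_\varpi\Big|\prec n^{-1/2+\kappa-\nu/4}\le n^{-1/2-4\kappa},
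\]
where the sum is over the selected $t$. With overwhelming probability, therefore, this supremum is at most $n^{-1/2-3\kappa}$ and \eqref{eq:carleman} holds for $Y_\varpi$.

For each integer $j$, choose a $j^{-1/\nu}$-net of the parameters with $n\in[j,j+1]$, such that every parameter is close to a net point with a value of $n$ at least as large. Its cardinality is polynomial in $j$. By the Borel--Cantelli lemma, almost surely both conclusions hold at all net points with $n$ large.

The remaining scales are estimated pathwise by Lemma \ref{lm:dyadic}:
\begin{align*}
[X_*\circ\Phi]_L+\sum_{t<hn^{-1/\nu}}[X_t\circ\Phi]_L&\le C/n,\\
\sum_{t>hL}[X_t\circ\Phi]_L\le Ch(hL)^{\nu-1}&\le Cn^{-1/2-\nu/4}.
\end{align*}
Since $X\in C^\nu_{loc}$, moving from $\varpi$ to a nearby net point $\varpi'$ changes $sX\circ\Phi$ by at most $C/n$. Finally, if $\gamma=ae^{sX}$ with $a\in C^\alpha_{loc}$ and $3\kappa\le\alpha-1/2$, then the unit scale oscillation of $\log a\circ\Phi$ is at most $Ch^\alpha\le Cn^{-1/2-3\kappa}$. Altogether, with $L'\ge L$ the radius belonging to $\varpi'$,
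\[
[\log(\gamma\circ\Phi)-2Y_{\varpi'}]_{L'}\le Cn^{-1/2-3\kappa}.
\]
We apply \eqref{eq:carleman} for $Y_{\varpi'}$ to the coefficient $\gamma\circ\Phi$. The prefactor is at most $Cn^{1/2+2\kappa}$, so the last term can be absorbed for large $n$. This proves the lemma.
\end{proof}

\subsection{Zeros of infinite order}

A function $E$ vanishes to infinite order at $x_*$ if $\|E\|_{L^2(B(x_*,r))}=O(r^j)$ as $r\to0$ for every $j$. The following deterministic lemma improves such decay, so that the weight can be applied.

\begin{lemma}\label{lm:flat}
Let $E$ satisfy \eqref{eq:S} near $x_*$ with positive $\gamma_i\in C^\nu$, and let $N(r)=\|E\|_{L^2(B(x_*,r))}$. If $E$ vanishes to infinite order at $x_*$, or if $x_*$ is a density point of $\{E=0\}$, then $N(r)\le C\exp(-r^{-\nu/3})$ for small $r$.
\end{lemma}

\begin{proof}
We may assume that $x_*=0$, $\gamma_i(0)=1$ and $N(r)>0$ for all $r$. The Laplacian of $E_i$ is a combination of first derivatives of $\nabla\wedge E_i$ and $\nabla\cdot(\gamma_iE_i)$, and of second derivatives of $(1-\gamma_i)E_i$. Restrict these three functions to $B_r$ and extend them by zero. The operator $\nabla^2\Delta^{-1}$ is bounded on $L^2(\R^d)$, and $\nabla\Delta^{-1}$ has norm $O(r)$ on $L^2(B_r)$. Hence there is a harmonic $E^r$ in $B_r$ with
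\begin{align}\label{eq:harm}
\|E-E^r\|_{L^2(B_r)}\le Cr^\nu N(r).
\end{align}
Moreover, $|E^r|\le Cr^{-d/2}N(r)$ on $B_{r/2}$. At a density point of $\{E=0\}$, these two bounds give $N(r/2)=o(N(r))$. So in both cases $E$ vanishes to infinite order.

Define
\[
r_j=j^{-3/\nu},\qquad\delta_j=\log\frac{r_j}{r_{j+1}},\qquad z_j=\log\frac{N(r_j)}{N(r_{j+1})}.
\]
The sequence $\delta_j$ is decreasing and comparable to $1/j$. Suppose that $j$ is large and $z_j\le2$, and let $N_i$ be the $L^2$ norm of $E^{r_j}/N(r_j)$ on $B_{r_{j+i}}$ for $i=0,1,2$. By \eqref{eq:harm}, $N_i=N(r_{j+i})/N(r_j)+O(j^{-3})$. For a harmonic function, the logarithm of the $L^2(B_r)$ norm is convex in $\log r$. Therefore
\[
\log\frac{N_1}{N_2}\le\frac{\delta_{j+1}}{\delta_j}\log\frac{N_0}{N_1}\le\frac{\delta_{j+1}}{\delta_j}z_j+Cj^{-3}.
\]
In particular, $N_2\ge c$, and hence $z_{j+1}=\log(N_1/N_2)+O(j^{-3})$. We obtain
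\[
\frac{z_{j+1}}{\delta_{j+1}}\le\frac{z_j}{\delta_j}+Cj^{-2}.
\]
If $z_j\le1$ for one sufficiently large $j$, induction gives $z_i/\delta_i\le1/\delta_j+1$ and $z_i\le2$ for all $i\ge j$. Then $N(r_i)$ is bounded below by a constant times a fixed power of $r_i$, which is a contradiction. Thus $z_j>1$ for all large $j$. This gives $N(r_j)\le Ce^{-j}$, which is the assertion.
\end{proof}

\subsection{Strong unique continuation}

We can now prove the main result.

\begin{theorem}\label{tm:main}
Let $X_1,\dots,X_l$ satisfy Assumption \ref{as:X}, with an arbitrary joint law. There is a deterministic $\vartheta\in(0,1)$ such that the following holds almost surely. Let $D\subset\R^d$ be open and connected, let $\gamma_i$ be $X_i$-admissible in $D$, and let $E$ satisfy \eqref{eq:S} in $D$.
\begin{itemize}
\item[(i)] For each compact $K\subset D$, there is a constant $C$, depending only on the realization, $K$, $C_0$ and the $\gamma_i$, such that
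\[
\|E\|_{L^2(B(x_*,2r))}\le C\|E\|_{L^2(B(x_*,r))}^\vartheta\|E\|_{L^2(B(x_*,8r))}^{1-\vartheta}
\]
whenever $r\le1/4$ and $B(x_*,8r)\subset K$.
\item[(ii)] If $E$ vanishes to infinite order at a point of $D$, or on a set of positive measure, then $E\equiv0$.
\end{itemize}
\end{theorem}

\begin{proof}
We work on the event where Lemmas \ref{lm:dyadic} and \ref{lm:chart} hold for every $X_i$, and choose $\kappa$ small enough for all $\gamma_i$. Let $0<2r_1\le r_2\le1$ and $B(x_*,2r_2)\subset K$. Put
\[
\varphi(x)=\tau|x-x_*|^{-\beta},\qquad\mathcal S(t,t')=\{x:t<|x-x_*|<t'\}.
\]
We claim that
\begin{align}\label{eq:annulus}
\int_{\mathcal S(r_1,r_2)}e^{2\varphi}|E|^2dx\le\int_{\mathcal S(r_1/2,r_1)\cup\mathcal S(r_2,2r_2)}e^{2\varphi}|E|^2dx\quad\text{if}~\tau r_2^{-\beta}\ge\tau_0,
\end{align}
where $\tau_0$ is independent of $E$, $x_*$, $r_1$ and $r_2$.

Given $x_0\in\mathcal S(r_1,r_2)$, take the chart with
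\[
r=|x_0-x_*|,\qquad rO\bm e_1=x_0-x_*,\qquad n=\beta\tau r^{-\beta}\ge\beta\tau_0.
\]
Then $\Phi(0)=x_0$, and \eqref{eq:convex} gives
\begin{align}\label{eq:phi}
\varphi(\Phi(y))=\varphi(x_0)+y_1+\frac\beta{4n}|y|^2\big(1+O(L/n)\big),\qquad y\in B_L.
\end{align}
The matrix $\Phi'(y)$ is $h\omega(y)$ times an orthogonal matrix, where $\omega(0)=1$ and $|\nabla\omega|\le C/n$. The fields $\widetilde E_i=h^{-1}(\Phi')^\top E_i\circ\Phi$ satisfy
\begin{align*}
|\nabla\wedge\widetilde E_i|&\le Ch\,|\nabla\wedge E_i|\circ\Phi,\\
\nabla\cdot\big(\omega^{d-2}(\gamma_i\circ\Phi)\widetilde E_i\big)&=h\omega^d\,\big(\nabla\cdot(\gamma_iE_i)\big)\circ\Phi.
\end{align*}
Since $h\le1/n$, the tuple $\widetilde E$ satisfies \eqref{eq:S} in $B_{2L}$ with coefficients $\gamma_i\circ\Phi$ and constant $C/n$. Apply Lemma \ref{lm:chart} to the fields $e^{y_1}\chi(2y/L)\widetilde E_i$ and sum over $i$. The terms in which the cutoff is not differentiated carry a factor $Cn^{-1/4}$ and can be absorbed. For large $\tau_0$ we get
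\[
\|e^{y_1}\widetilde E\|_{L^2(B_{L/2})}\le n\|e^{y_1}\widetilde E\|_{L^2(B_L\setminus B_{L/2})}.
\]
The quadratic term in \eqref{eq:phi} is bounded on $B_2$, and is at least $cn^{2\kappa}$ on $B_L\setminus B_{L/2}$. Returning to the variable $x$, we obtain
\[
\int_{B(x_0,h)}e^{2\varphi}|E|^2dx\le Cn^2e^{-cn^{2\kappa}}\int_{B(x_0,2hL)}e^{2\varphi}|E|^2dx.
\]
Here $h$, $n$ and $L$ are functions of $x_0$. They vary by bounded factors over $B(x_0,2hL)$, because $hL/r=n^{-1/2+\kappa}$ is small. Multiply by $h^{-d}$, integrate over $x_0\in\mathcal S(r_1,r_2)$, and use Fubini's theorem:
\[
\int_{\mathcal S(r_1,r_2)}e^{2\varphi}|E|^2dx\le C\sup_{n\ge\beta\tau_0}\big(n^{d+2}e^{-cn^{2\kappa}}\big)\int_{\mathcal S(r_1/2,2r_2)}e^{2\varphi}|E|^2dx.
\]
The prefactor is at most $1/2$ for large $\tau_0$, which proves \eqref{eq:annulus}.

(i) Let $N(r)=\|E\|_{L^2(B(x_*,r))}$. Taking $r_1=r$, $r_2=4r$ and $\tau=tr^\beta$ in \eqref{eq:annulus} yields
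\[
N(2r)\le2e^{(2^\beta-2^{-\beta})t}N(r)+e^{-(2^{-\beta}-4^{-\beta})t}N(8r),\qquad t\ge4^\beta\tau_0.
\]
Since $N(2r)\le N(8r)$, this holds for all $t\ge0$ after multiplying the right side by a constant. Optimizing in $t$ gives (i) with $\vartheta=(2^{-\beta}-4^{-\beta})/(2^\beta-4^{-\beta})$.

(ii) In either case Lemma \ref{lm:flat} applies at some point $x_*\in D$. Fix a small $r_2$. As $\beta<\nu/3$, the integral over $\mathcal S(r_1/2,r_1)$ in \eqref{eq:annulus} tends to zero with $r_1$. Hence
\[
\int_{B(x_*,r_2)}e^{2\tau(|x-x_*|^{-\beta}-r_2^{-\beta})}|E|^2dx\le N(2r_2)^2.
\]
Letting $\tau\to\infty$ shows that $E=0$ in $B(x_*,r_2)$. By (i) and the connectedness of $D$, we conclude that $E\equiv0$.
\end{proof}

\section{The acoustic scattering problem}

In this section we apply Theorem \ref{tm:main} to \eqref{eq:A}, allowing a distribution as the coefficient of order zero.

\begin{assumption}\label{as:rho}
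Locally, $\rho=\nabla\cdot b+b_0$ with real-valued $b\in C^\delta$ for some $\delta>0$ and $b_0\in L^\infty$.
\end{assumption}

For $u\in H^1_{loc}$, the product $\rho u$ is then defined as $\nabla\cdot(bu)-b\cdot\nabla u+b_0u$. The assumption holds for every real distribution of H\"older regularity greater than $-1$: after localization, take $b_0=(I-\Delta)^{-1}\rho$ and $b=-\nabla b_0$. By \cite[Lemma 2.2]{LW21} and the Sobolev embedding, it holds almost surely for microlocally isotropic fields of order $-m_\rho$ with $m_\rho>d-2$.

\subsection{Unique continuation}

We first reduce the scalar equation to \eqref{eq:S}.

\begin{theorem}\label{tm:scalar}
Let $X$ satisfy Assumption \ref{as:X}. The following holds almost surely. Let $\gamma$ be $X$-admissible in a connected open set $D$, let $\rho$ satisfy Assumption \ref{as:rho}, and let $u\in H^1_{loc}(D)$ satisfy
\[
|\nabla\cdot(\gamma\nabla u)+\rho u|\le C(|u|+|\nabla u|).
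\]
If $u$ vanishes to infinite order at a point, or on a set of positive measure, then $u\equiv0$.
\end{theorem}

\begin{proof}
Write $\mathcal L=\nabla\cdot\gamma\nabla+\rho$, and assume that $\delta\le\nu$. Every point of $D$ is the center of a ball $B$ in which $\mathcal L\psi=0$ has a positive solution $\psi\in C^{1,\delta}(\overline B)$. Indeed, when a ball of radius $r$ is rescaled to $B_1$, the coefficients $b$ and $b_0$ become $O(r)$ in $C^\delta$ and $L^\infty$, respectively. The Schauder theory \cite[Theorems 8.33 and 8.34]{GT01} and the contraction principle then give a solution with boundary value $1$, which is $1+O(r)$ in $C^{1,\delta}(\overline{B_1})$.

Let $w=u/\psi$. Then
\[
\nabla\cdot(\gamma\psi^2\nabla w)=\psi\mathcal Lu-u\mathcal L\psi=\psi\mathcal Lu\quad\text{in}~B.
\]
Hence $E_1=\nabla w$ and $E_2=w\bm e_1$ satisfy \eqref{eq:S} with the $X$-admissible coefficients $\gamma_1=\gamma\psi^2$ and $\gamma_2=1$. If $u$ vanishes to infinite order at a point of $B$, so does $E$, by Caccioppoli's inequality. If $u$ vanishes on a subset of $B$ of positive measure, so does $E$, because $\nabla w=0$ almost everywhere on $\{w=0\}$. In both cases Theorem \ref{tm:main} gives $u=0$ in $B$. The result follows by connectedness.
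\end{proof}

Now let $d=3$, $\gamma=1$ and $\rho=\dot W$. The operator $-\Delta-k^2\dot W$ is then defined as a limit of mollified operators corrected by diverging constants. We use the following description of the limit \cite{GUZ20,MZ22}. Let $X=(I-\Delta)^{-1}\dot W$. Almost surely, there are a real function $X^\sharp$, which belongs to $C^\alpha_{loc}$ for all $\alpha<1$, and a real distribution $\rho^\sharp$ of local H\"older regularity greater than $-1$, such that the quadratic form of the limit is
\[
\int e^{2\Upsilon}|\nabla v|^2dx-\langle\rho^\sharp,|v|^2\rangle,\qquad u=e^\Upsilon v,\quad\Upsilon=k^2X+X^\sharp,
\]
for compactly supported $v\in H^1$. Accordingly, for $z\in\mathbb C$, a solution of the renormalized equation $\Delta u+k^2\dot Wu+zu=0$ in $D$ is a function $u=e^\Upsilon v$ with $v\in H^1_{loc}(D)$ and
\begin{align}\label{eq:renorm}
\nabla\cdot(e^{2\Upsilon}\nabla v)+\rho^\sharp v+ze^{2\Upsilon}v=0.
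\end{align}
This covers the Helmholtz equation, for which $z=k^2$, and the eigenfunctions of the Anderson Hamiltonian.

\begin{theorem}\label{tm:white}
Let $d=3$ and $k>0$. Almost surely, for every $z\in\mathbb C$ and every connected open set $D$, a solution of the renormalized equation in $D$ which vanishes to infinite order at a point, or on a set of positive measure, vanishes identically.
\end{theorem}

\begin{proof}
The field $X$ satisfies Assumption \ref{as:X} with $m=4$, and $e^{2\Upsilon}$ is $X$-admissible with $s=2k^2$ and $a=e^{2X^\sharp}$. Since Theorem \ref{tm:scalar} allows $a$ and $\rho$ to depend on the realization, it applies to \eqref{eq:renorm}.
\end{proof}

\subsection{Well-posedness}

In the rest of the paper, $d=2$ or $3$, and $D$ is a bounded Lipschitz domain with connected exterior. A coefficient is called an \emph{$X$-medium in $D$} if it equals one outside $D$ and agrees in $D$ with a function which is $X$-admissible in $\R^d$.

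\begin{theorem}\label{tm:wellA}
Let $X$ satisfy Assumption \ref{as:X}. The following holds almost surely. Let $\gamma$ be an $X$-medium in $D$, and let $\rho$ be supported in $\overline D$ and satisfy Assumption \ref{as:rho}. Then, for every $k>0$ and every compactly supported $f\in H^{-1}(\R^d)$, the problem \eqref{eq:A}--\eqref{eq:RCA} has a unique solution $u\in H^1_{loc}(\R^d)$.
\end{theorem}

\begin{proof}
Let $B$ be a ball containing $\overline D$ and the support of $f$, and let $\mathcal N$ be the outgoing Dirichlet-to-Neumann map on $\partial B$. The problem is equivalent to a variational problem on $H^1(B)$ with the form
\[
\int_B(\gamma\nabla u\cdot\nabla\bar v-k^2u\bar v)\,dx-k^2\langle\rho u,v\rangle-\int_{\partial B}(\mathcal Nu)\bar v\,ds.
\]
By Assumption \ref{as:rho} and the compact embedding of $H^1(B)$ in $L^2(B)$, the term containing $\rho$ is compact. Hence the form is coercive up to a compact one, and it suffices to prove uniqueness (cf. \cite{CK13}).

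Let $f=0$. Taking $v=u$ and using that $\gamma$ and $\rho$ are real gives ${\rm Im}\int_{\partial B}(\mathcal Nu)\bar u\,ds=0$. By Rellich's lemma and analyticity, $u=0$ outside $D$. The equation therefore remains valid in $\R^d$ when $\gamma$ is replaced by its admissible extension. Theorem \ref{tm:scalar} gives $u\equiv0$.
\end{proof}

In particular, $\rho$ and $f$ may be microlocally isotropic fields of orders $-m_\rho$ and $-m_f$ with $m_\rho,m_f>d-2$, correlated with $X$ and with each other in any way.

\section{The electromagnetic scattering problem}

Maxwell's equations are already of the form \eqref{eq:S}. We use the Fredholm alternative for bounded measurable media \cite{PWW01,K07}: if $\varepsilon$ and $\mu$ lie between two positive constants and equal one outside a compact set, then uniqueness for \eqref{eq:M}--\eqref{eq:RCM} implies existence for every compactly supported $\bm J\in L^2(\R^3)^3$.

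\begin{theorem}\label{tm:wellM}
Let $d=3$, and let $X_1$ and $X_2$ satisfy Assumption \ref{as:X}. Almost surely, the following hold for every $k>0$.
\begin{itemize}
\item[(i)] Let $\varepsilon$ be $X_1$-admissible and $\mu$ be $X_2$-admissible in a connected open set. If a locally square integrable solution $(\bm E,\bm H)$ of \eqref{eq:M} with $\bm J=0$ in this set vanishes to infinite order at a point, or on a set of positive measure, then it vanishes identically.
\item[(ii)] Let $\varepsilon$ be an $X_1$-medium and $\mu$ an $X_2$-medium in $D$. For every compactly supported $\bm J\in L^2(\R^3)^3$, the problem \eqref{eq:M}--\eqref{eq:RCM} has a unique solution $\bm E,\bm H\in H_{loc}({\rm curl},\R^3)$.
\end{itemize}
\end{theorem}

\begin{proof}
(i) Taking the divergence in \eqref{eq:M} gives $\nabla\cdot(\varepsilon\bm E)=\nabla\cdot(\mu\bm H)=0$. Thus $(\bm E,\bm H)$ satisfies \eqref{eq:S} with $\gamma_1=\varepsilon$ and $\gamma_2=\mu$ on every relatively compact subdomain, and Theorem \ref{tm:main} applies.

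(ii) It suffices to consider $\bm J=0$. For a ball $B\supset\overline D$ with outward normal $\bm n$, integration by parts gives
\[
\int_{\partial B}(\bm n\times\bm E)\cdot\overline{\bm H}\,ds=\ii k\int_B\big(\mu|\bm H|^2-\varepsilon|\bm E|^2\big)dx,
\]
which has zero real part. By Rellich's lemma for Maxwell's equations \cite[Chapter 6]{CK13} and analyticity, both fields vanish outside $D$. They therefore solve \eqref{eq:M} in $\R^3$ with $\varepsilon$ and $\mu$ replaced by their admissible extensions, and they vanish by (i).
\end{proof}

\end{document}
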